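\documentclass[reqno,12pt]{amsart}
\usepackage[left=1.2in,right=1.2in,top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathscr H}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks

\title[Yamabe-type equation for the Folland--Stein operators]{Classification of ground states of the Yamabe-type equation for the Folland--Stein operators on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the best constant and all extremals in the Sobolev inequality for every positive Folland--Stein operator $\mathcal L_\alpha$ on the Heisenberg group, and so for the Kohn Laplacian on $(0,q)$-forms, $0<q<n$. We classify the solutions of Morse index one of the corresponding Yamabe-type equation and prove stability. These results come from a sharp Hardy--Littlewood--Sobolev inequality for a two-parameter family of complex kernels, whose diagonal is the Frank--Lieb inequality.
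\end{abstract}
\maketitle

\section{Introduction}

On the Heisenberg group $\Hn=\mathbb C^n\times\mathbb R$, $n\ge1$, consider the Folland--Stein operators
\[
\mathcal L_\alpha=-\frac12\sum_{\nu=1}^n(Z_\nu\bar Z_\nu+\bar Z_\nu Z_\nu)+i\alpha\partial_t,
\qquad Z_\nu=\partial_{z_\nu}+i\bar z_\nu\partial_t,\qquad -n<\alpha<n .
\]
We study complex-valued solutions of
\begin{equation}\label{eq}
\mathcal L_\alpha u=(n^2-\alpha^2)|u|^{\frac{4}{Q-2}}u,\qquad u\in\mathscr D^{1,2}(\Hn),\quad u\not\equiv0,
\end{equation}
where $Q=2n+2$. The operator $\mathcal L_0$ is the sub-Laplacian, and $\mathcal L_{n-2q}$ is the Kohn Laplacian on $(0,q)$-forms. Equation \eqref{eq} is the Euler--Lagrange equation of the Sobolev inequality for $\mathcal L_\alpha$, which goes back to Folland and Stein \cite{FS}.

For $\alpha=0$, \eqref{eq} is the CR Yamabe equation. Its positive solutions were classified by Jerison and Lee \cite{JL}; see Li \cite{Li} for solutions of arbitrary energy. Garofalo and Vassilev \cite{GV} conjectured the same classification for the sub-Laplacian of any group of Heisenberg type. The quaternionic case is due to Ivanov, Minchev and Vassilev \cite{IMV1,IMV2}, and the octonionic case to Lin \cite{Lin}. On all groups of Heisenberg type, Q.~Yang \cite{QY} computed the best constant, and Z.~Yang \cite{ZY} identified the extremals and proved their stability.

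All these works treat the sub-Laplacian. For $\alpha\ne0$ we know of no earlier determination of the best constant. The obvious comparison $\mathcal L_\alpha\ge(1-|\alpha|/n)\mathcal L_0$ does not give it. Since solutions are now complex, we replace positivity by a variational condition. The \emph{Morse index} of a solution is its index over $\mathbb R$ as a critical point of the functional
\[
\frac12E_\alpha(u)-(n^2-\alpha^2)\frac{Q-2}{2Q}\int_{\Hn}|u|^{\frac{2Q}{Q-2}},
\qquad E_\alpha(u)=\int_{\Hn}\bar u\,\mathcal L_\alpha u .
\]
It is always at least one.

\begin{theorem}\label{T1}
Let $|\alpha|<n$. A solution of \eqref{eq} has Morse index one if and only if, up to dilation, translation and a constant factor of modulus one, it equals
\begin{equation}\label{U}
U_\alpha(z,t)=(1+|z|^2-it)^{-\frac{n+\alpha}2}(1+|z|^2+it)^{-\frac{n-\alpha}2}.
\end{equation}
\end{theorem}

Let $\mathcal M_\alpha$ be the set of complex multiples of the dilates and translates of $U_\alpha$.

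\begin{theorem}\label{T2}
Let $|\alpha|<n$. There is $c=c(n,\alpha)>0$ such that, for all $u\in\mathscr D^{1,2}(\Hn)$,
\begin{equation}\label{sob}
E_\alpha(u)-\frac{\pi(n^2-\alpha^2)}{(4^nn!)^{1/(n+1)}}\,\|u\|_{\frac{2Q}{Q-2}}^2\ \ge\ c\inf_{U\in\mathcal M_\alpha}E_\alpha(u-U).
\end{equation}
The left side vanishes exactly on $\mathcal M_\alpha$.
\end{theorem}

\begin{corollary}\label{C1}
Let $0<q<n$. Every $(0,q)$-form $\omega$ with coefficients in $\mathscr D^{1,2}(\Hn)$ satisfies
\[
\|\bar\partial_b\omega\|_2^2+\|\bar\partial_b^*\omega\|_2^2\ \ge\ \frac{4\pi q(n-q)}{(4^nn!)^{1/(n+1)}}\,\|\omega\|_{\frac{2Q}{Q-2}}^2 ,
\]
where the forms $d\bar z^I$ are orthonormal. Equality holds exactly when $\omega=U\omega_0$, with $U\in\mathcal M_{n-2q}$ and $\omega_0$ a form with constant coefficients.
\end{corollary}

Frank and Lieb \cite{FL} extended the Jerison--Lee inequality to all Riesz kernels on $\Hn$; quaternionic and octonionic versions are in \cite{CLZ1,CLZ2}. The fundamental solution of $\mathcal L_\alpha$ is not a Riesz kernel. It belongs to the family
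\[
k_{a,b}(z,t)=(|z|^2-it)^{-a}(|z|^2+it)^{-b},
\]
and we obtain the sharp inequality for all of these kernels with $a,b>0$, $a+b<n+1$. The case $a=b$ is the theorem of \cite{FL}.

\begin{theorem}\label{T3}
Let $a,b>0$, $a+b<d:=n+1$ and $p'=\frac{2d}{2d-a-b}$. Then
\[
\bigg|\iint k_{a,b}(\eta^{-1}\xi)F(\eta)\overline{G(\xi)}\,d\eta\,d\xi\bigg|
\le\Big(\frac{\pi^{d}}{2^{n-1}n!}\Big)^{\frac{a+b}{d}}\frac{n!\,\Gamma(d-a-b)}{\Gamma(d-a)\Gamma(d-b)}\|F\|_{p'}\|G\|_{p'} .
\]
For nonzero $F,G$, equality holds exactly when, after one common dilation and translation, both are multiples of
$(1+|z|^2-it)^{b-d}(1+|z|^2+it)^{a-d}$.
\end{theorem}

The endpoint $b=0$ concerns holomorphic functions, and there the range of $a$ is unrestricted. Let $\HH_a$ be the Hilbert space on the unit ball $\mathbb B\subset\mathbb C^d$ with reproducing kernel $(1-\zeta\cdot\bar y)^{-a}$. Let $H^p$ be the Hardy space, with normalized surface measure.

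\begin{theorem}\label{T4}
Let $p=2d/a$. Then $\|f\|_{H^p}\le\|f\|_{\HH_a}$ if $0<a<d$, and $\|f\|_{\HH_a}\le\|f\|_{H^p}$ if $a>d$. In both cases equality holds exactly for the multiples of the reproducing kernels.
\end{theorem}

In the disc these inequalities were conjectured in \cite{BOSZ} and proved by Kulikov \cite{K} and Llinares \cite{Ll}. In the ball, Kulikov's method needs the isoperimetric inequality of complex hyperbolic space. Our proof does not use it.

Our results are confined to groups with one-dimensional centre, and we do not settle the Garofalo--Vassilev conjecture. The index hypothesis in Theorem \ref{T1} cannot simply be dropped, since for $\alpha=0$ there are sign-changing solutions \cite{MM}.

We use the method of Frank and Lieb \cite{FL}: centre an extremal as in Hersch \cite{H}, then test its second variation. We also use the subcritical approximation of Hang and Wang \cite{HW}. Commutator formulations of the method are due to Case \cite{Ca} and, on the CR sphere, to Yan \cite{Ya}. The stability proof follows the scheme of Bianchi and Egnell \cite{BE}; for $\alpha=0$ see \cite{Lo}. When $a\neq b$, the real test functions of \cite{FL} give no information, because their second variation is strictly positive already at the extremal. The new point is the choice \eqref{tests} of complex test functions. They vary modulus and phase together, in the ratio $(a+b):(a-b)$.

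\textbf{Convention}: \textit{$d=n+1$; $j,k$ are nonnegative integers; $(x)_j=x(x+1)\cdots(x+j-1)$; complex powers are principal.}

Section \ref{s2} introduces the function spaces on the sphere and their symmetries. Section \ref{s3} contains the commutator identity. The theorems are proved in Section \ref{s4}.

\section{Notations}\label{s2}

Until Section \ref{hol} we fix $a,b>0$ with $s:=d-a-b>0$, and we put
\[
p=\frac{2d}{a+b},\qquad\text{so that}\qquad p-2=\frac{2s}{a+b}.
\]
Let $\Sp=\partial\mathbb B$, with normalized measure $\sigma$, and let $(f,g)=\int f\bar g\,d\sigma$. The spaces $H_{jk}$ of harmonic polynomials of bidegree $(j,k)$ are irreducible and pairwise inequivalent under $U(d)$, and $L^2(\Sp)$ is their orthogonal sum \cite[Ch.~12]{R}. Write $f=\sum f_{jk}$ accordingly. We define $\HH$ as the space of $f\in L^2(\Sp)$ with finite norm
\begin{equation}\label{norm}
\|f\|^2=\sum_{j,k}\lambda_{jk}\|f_{jk}\|_2^2,\qquad
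\lambda_{jk}=\frac{(d-b)_j\,(d-a)_k}{(a)_j\,(b)_k}.
\end{equation}
Thus $\lambda_{00}=1$, and $\lambda_{jk}$ is strictly increasing in each index. We also set
\[
Kg(\zeta)=\int_\Sp(1-\zeta\cdot\bar\eta)^{-a}(1-\eta\cdot\bar\zeta)^{-b}g(\eta)\,d\sigma(\eta),
\qquad\gamma=\frac{\Gamma(d)\Gamma(s)}{\Gamma(d-a)\Gamma(d-b)} .
\]
Recall that $\int|1-\zeta\cdot\bar\eta|^{-\kappa}d\sigma(\eta)<\infty$ for $\kappa<d$ \cite[1.4.10]{R}. The next formula is classical; see \cite{ABC}.

\begin{lemma}\label{eig}
$K=\gamma/\lambda_{jk}$ on $H_{jk}$.
\end{lemma}

\begin{proof}
For $r<1$, let $K_r$ have kernel $(1-r\zeta\cdot\bar\eta)^{-a}(1-r\eta\cdot\bar\zeta)^{-b}$, and let $g\in H_{jk}$. The mean over $\Sp$ of a polynomial of bidegree $(N,N)$ is its standard Gaussian mean divided by $(d)_N$. In Wick's formula, contractions of $g$ with itself vanish because $g$ is harmonic. Hence, for $l\ge0$,
\[
\int_\Sp(\zeta\cdot\bar\eta)^{j+l}(\eta\cdot\bar\zeta)^{k+l}g(\eta)\,d\sigma(\eta)=\frac{(j+l)!\,(k+l)!}{l!\,(d)_{j+k+l}}\,g(\zeta),
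\]
and all other pairs of exponents give zero. By the binomial series,
\[
K_rg=\frac{(a)_j(b)_k}{(d)_{j+k}}\,r^{j+k}\,{}_2F_1(a+j,b+k;d+j+k;r^2)\,g .
\]
Let $r\to1$, using $|1-r\zeta\cdot\bar\eta|\ge\frac12|1-\zeta\cdot\bar\eta|$. Gauss's summation formula gives the result.
\end{proof}

\begin{lemma}\label{cpt}
For $2\le q<p$, the space $\HH$ embeds compactly in $L^q(\Sp)$.
\end{lemma}

\begin{proof}
Since $(a+b)q/2<d$, the kernel of $K_r$ converges to that of $K$ in $L^{q/2}$ of either variable, uniformly in the other. By Young's inequality, $K_r\to K$ in norm as operators from $L^{q'}$ to $L^q$. So $K$ is compact. Lemma \ref{eig} gives $|(f,g)|^2\le\gamma^{-1}\|f\|^2(Kg,g)$. Therefore the embedding $\iota:\HH\to L^q$ is bounded, and $\iota\iota^*=\gamma^{-1}K$. As $\iota\iota^*$ is compact, so is $\iota$.
\end{proof}

For $y\in\mathbb B$, let $\phi_y$ be the standard involution of $\mathbb B$ exchanging $0$ and $y$, and put
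\[
J_y(\zeta)=\frac{(1-|y|^2)^{1/2}}{1-\zeta\cdot\bar y}.
\]
By \cite[2.2.2 and 3.3.8]{R}, $\phi_y$ has Jacobian $|J_y|^{2d}$ on $\Sp$, and
\begin{equation}\label{mob}
1-\phi_y(\zeta)\cdot\overline{\phi_y(\eta)}=J_y(\zeta)\overline{J_y(\eta)}\,(1-\zeta\cdot\bar\eta),
\qquad J_y\circ\phi_y=J_y^{-1}.
\end{equation}
By continuity, \eqref{mob} also holds for principal logarithms. We define two involutions,
\[
\pi_yf=J_y^{\,a}\bar J_y^{\,b}\,f\circ\phi_y,\qquad
\pi_y'g=J_y^{\,d-b}\bar J_y^{\,d-a}\,g\circ\phi_y .
\]

\begin{lemma}\label{inv}
We have $\|\pi_yf\|=\|f\|$ and, for $q>0$,
\begin{equation}\label{lq}
\|\pi_yf\|_q^q=\int_\Sp|f|^q|J_y|^{2d-(a+b)q}\,d\sigma .
\end{equation}
In particular $\pi_y$ preserves the $L^p$ norm.
\end{lemma}

\begin{proof}
Changing variables and using \eqref{mob} gives \eqref{lq}, together with $(\pi_yf,\pi'_yg)=(f,g)$ and $K\pi_y'=\pi_yK$. By Lemma \ref{eig},
\[
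\|f\|^2=\sup_{g\in C^\infty(\Sp)}\big\{2\re(f,g)-\gamma^{-1}(Kg,g)\big\},
\]
and this expression is invariant.
\end{proof}

We call $f$ \emph{$q$-centred} if $\int|f|^q\zeta\,d\sigma=0$.

\begin{lemma}\label{centre}
If $0\ne f\in L^p(\Sp)$, then $\pi_yf$ is $p$-centred for some $y\in\mathbb B$.
\end{lemma}

\begin{proof}
Let $\|f\|_p=1$ and $F_f(y)=-\int|f|^p\log|J_y|^2d\sigma$. Choose $\rho>0$ such that every set $\{\zeta:|1-\zeta\cdot\bar y|<\rho\}$ has mass at most $1/4$ for $|f|^pd\sigma$. Since $|1-\zeta\cdot\bar y|\ge1-|y|$, we get $F_f(y)\ge-\frac12\log(1-|y|)-C$. Hence $F_f$ attains its minimum at some $y_0$. By \eqref{mob}, $F_{\pi_{y_0}f}-F_f\circ\phi_{y_0}$ is constant. So $F_{\pi_{y_0}f}$ has a minimum at $0$. The vanishing of its gradient there is the centring condition.
\end{proof}

\section{A commutator identity}\label{s3}

Put $c_0(x)=1$, and $c_k(x)=\frac{n-x}{k+n-x}$ for $k\ge1$ and $0<x<d$.

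\begin{proposition}\label{comm}
For $f\in\HH$,
\begin{align}
\sum_{\nu=1}^d\|\zeta_\nu f\|^2&=\sum_{j,k}\Big(1+\frac{s\,c_k(a)}{j+a}\Big)\lambda_{jk}\|f_{jk}\|_2^2,\label{c1}\\
\sum_{\nu=1}^d\|\bar\zeta_\nu f\|^2&=\sum_{j,k}\Big(1+\frac{s\,c_j(b)}{k+b}\Big)\lambda_{jk}\|f_{jk}\|_2^2.\label{c2}
\end{align}
\end{proposition}

\begin{proof}
Complex conjugation exchanges $a$ with $b$ and $j$ with $k$, so we only prove \eqref{c1}. Its coefficients are bounded, so we may take $f$ to be a polynomial. The left side is a $U(d)$-invariant Hermitian form. By Schur's lemma, it is enough to treat $f\in H_{jk}$.

Let $N=j+k+n$. On $\Sp$ we have $\zeta_\nu f=P_\nu+R_\nu$, where
\[
R_\nu=N^{-1}\partial_{\bar\zeta_\nu}f\in H_{j,k-1},\qquad
P_\nu=\zeta_\nu f-|\zeta|^2R_\nu\in H_{j+1,k}.
\]
Here $P_\nu$ is harmonic because $\sum_\mu\partial_{\zeta_\mu}\partial_{\bar\zeta_\mu}$ maps both $\zeta_\nu f$ and $|\zeta|^2R_\nu$ to $NR_\nu$. Euler's identity gives
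\[
\sum_\nu\|R_\nu\|_2^2=\sum_\nu(\bar\zeta_\nu R_\nu,f)=\frac kN\|f\|_2^2,
\qquad\text{hence}\qquad
\sum_\nu\|P_\nu\|_2^2=\frac{j+n}N\|f\|_2^2 .
\]
From \eqref{norm},
\[
\frac{\lambda_{j+1,k}}{\lambda_{jk}}=1+\frac s{j+a},\qquad
\frac{\lambda_{j,k-1}}{\lambda_{jk}}=1-\frac s{k+n-a}\quad(k\ge1).
\]
This proves \eqref{c1} for $k=0$. For $k\ge1$, it remains to note that
\[
\frac1N\Big(\frac{j+n}{j+a}-\frac k{k+n-a}\Big)=\frac{n-a}{(j+a)(k+n-a)} .\qedhere
\]
\end{proof}

Our test functions form the family
\begin{equation}\label{tests}
\Phi=\big\{\,a\zeta_\nu+b\bar\zeta_\nu,\ \ i(a\zeta_\nu-b\bar\zeta_\nu)\ :\ 1\le\nu\le d\,\big\}.
\end{equation}
For $0\ne f\in L^q$ and bounded $\varphi$, we define
\[
M_q(\varphi)=\|f\|_q^{-q}\int_\Sp|f|^q\big(|\varphi|^2+(q-2)(\re\varphi)^2\big)d\sigma .
\]
If $f$ is $q$-centred and $\varphi\in\Phi$, expanding $|1+\varepsilon\varphi|^q$ gives
\begin{equation}\label{exp}
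\|(1+\varepsilon\varphi)f\|_q^2=\|f\|_q^2\big(1+\varepsilon^2M_q(\varphi)+O(\varepsilon^3)\big).
\end{equation}
The error is uniform in $f$.

\begin{theorem}[Summed second variation]\label{key}
For $2\le q\le p$ and $0\ne f\in\HH\cap L^q$,
\begin{equation}\label{sum}
\sum_{\varphi\in\Phi}\big(\|\varphi f\|^2-M_q(\varphi)\|f\|^2\big)
\le(a+b)^2\Big[(p-q)\|f\|^2-\frac{p-2}{d+1}\|f-f_{00}\|^2\Big].
\end{equation}
\end{theorem}

\begin{proof}
On $\Sp$ we have $\sum_\Phi|\varphi|^2=2(a^2+b^2)$ and $\sum_\Phi(\re\varphi)^2=(a+b)^2$. Hence
\[
\sum_\Phi M_q(\varphi)=2(a^2+b^2)+(q-2)(a+b)^2 .
\]
The parallelogram law and Proposition \ref{comm} give
\[
\sum_\Phi\|\varphi f\|^2=2(a^2+b^2)\|f\|^2+2s\sum_{j,k}\Big(\frac{a^2c_k(a)}{j+a}+\frac{b^2c_j(b)}{k+b}\Big)\lambda_{jk}\|f_{jk}\|_2^2 .
\]
The last bracket equals $a+b$ for $(j,k)=(0,0)$. For every other pair,
\[
\frac{a\,c_k(a)}{j+a}\le\max\Big\{\frac a{a+1},\frac{(n-a)_+}{d-a}\Big\}\le\frac d{d+1},
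\]
and likewise for the term with $b$. So the bracket is at most $\frac d{d+1}(a+b)$. Since $2s(a+b)=(p-2)(a+b)^2$, \eqref{sum} follows.
\end{proof}

\section{Proof of the main results}\label{s4}

\subsection{The inequality on the sphere}
Let $\mathcal M=\{c\,\pi_y1:c\in\mathbb C,\ y\in\mathbb B\}$.

\begin{proposition}\label{sphere}
$\|f\|_p\le\|f\|$ for all $f\in\HH$, with equality exactly on $\mathcal M$.
\end{proposition}

\begin{proof}
Let $2<q<p$, and let $C_q$ be the norm of the embedding $\HH\to L^q$. By Lemma \ref{cpt}, it is attained by some $f$ with $\|f\|=1$. By Lemma \ref{inv}, the right side of \eqref{lq} is maximal at $y=0$. We have $|J_y|=1+\re(\zeta\cdot\bar y)+O(|y|^2)$ and $2d\ne(a+b)q$. Therefore $f$ is $q$-centred.

Apply $\|\cdot\|_q^2\le C_q^2\|\cdot\|^2$ to $(1\pm\varepsilon\varphi)f$, and add the two inequalities. By \eqref{exp},
\begin{equation}\label{second}
\|\varphi f\|^2\ge M_q(\varphi)\|f\|^2\qquad\text{for all }\varphi\in\Phi .
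\end{equation}
Theorem \ref{key} now gives
\[
\|f-f_{00}\|^2\le\delta_q^2:=\frac{(d+1)(p-q)}{p-2}.
\]
Consequently
\[
C_q=\|f\|_q\le|f_{00}|+\|f-f_{00}\|_q\le1+C_q\delta_q .
\]
Thus $\limsup_{q\uparrow p}C_q\le1$, which proves the inequality.

Equality holds on $\mathcal M$ by Lemma \ref{inv}. Conversely, let $f\ne0$ give equality. By Lemma \ref{centre}, we may assume that $f$ is $p$-centred. Then \eqref{second} holds with $q=p$, and \eqref{sum} forces $f=f_{00}$.
\end{proof}

\begin{proposition}\label{index}
A nonzero critical point of $\frac12\|f\|^2-\frac1p\|f\|_p^p$ has Morse index one if and only if it is $e^{i\theta}\pi_y1$ for some $\theta$ and $y$.
\end{proposition}

\begin{proof}
The functional is of class $C^2$ and is invariant under $\pi_y$. So we may assume that the critical point $f$ is $p$-centred. It satisfies $\|f\|^2=\|f\|_p^p$. Its Hessian $\mathcal Q$ satisfies
\[
\mathcal Q(f,\psi)=-(p-2)\re\int|f|^{p-2}\bar f\psi\,d\sigma,\qquad
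\mathcal Q(\varphi f,\varphi f)=\|\varphi f\|^2-M_p(\varphi)\|f\|^2 .
\]
Hence $\mathcal Q(f,f)<0$, and $\mathcal Q(f,\varphi f)=0$ for $\varphi\in\Phi$. If the index is one, $\mathcal Q$ is nonnegative on the $\mathcal Q$-orthogonal complement of $f$. Then \eqref{second} holds with $q=p$. By \eqref{sum}, $f$ is constant, and the equation gives $|f|=1$.

Conversely, by Proposition \ref{sphere}, the Hessian at $f=1$ is nonnegative on the real hyperplane $\re\psi_{00}=0$. So the index is one.
\end{proof}

\subsection{Stability}

\begin{proposition}\label{stab}
There is $c>0$ such that $\|f\|^2-\|f\|_p^2\ge c\inf_{g\in\mathcal M}\|f-g\|^2$ for all $f\in\HH$.
\end{proposition}

\begin{proof}
Suppose not, and take a sequence along which the quotient of the two sides tends to $0$. We may assume that its terms $f$ are $p$-centred, with $\|f\|_p=1$. The distance from $f$ to $\mathcal M$ is at most $\|f\|$, so $D:=\|f\|^2-1\to0$.

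Apply Proposition \ref{sphere} to $(1\pm\varepsilon\varphi)f$. By \eqref{exp}, for small $\varepsilon>0$,
\[
\|\varphi f\|^2\ge M_p(\varphi)-D\varepsilon^{-2}-C\varepsilon .
\]
Theorem \ref{key} then gives $\|f-f_{00}\|^2\le C(D\varepsilon^{-2}+\varepsilon)$. Therefore $f=f_{00}(1+\psi)$, with $\psi_{00}=0$, $\|\psi\|\to0$ and $|f_{00}|\to1$.

Since $p>2$ and $\|\psi\|_p\le\|\psi\|$, Taylor's formula yields
\[
\|1+\psi\|^2-\|1+\psi\|_p^2=\sum x_{jk}-(p-2)\|\re\psi\|_2^2+o(\|\psi\|^2),
\]
where $x_{jk}=(\lambda_{jk}-1)\|\psi_{jk}\|_2^2$. Expanding the centring condition shows that the components of $\re\psi$ in $H_{10}$ and $H_{01}$ are $O(\|\psi\|^2)$.

For the other components, we use $(\re\psi)_{jk}=\frac12(\psi_{jk}+\overline{\psi_{kj}})$. By the Cauchy--Schwarz inequality,
\[
\|(\re\psi)_{jk}\|_2^2\le\frac{\tau_{jk}}4(x_{jk}+x_{kj}),\qquad
\tau_{jk}=\frac1{\lambda_{jk}-1}+\frac1{\lambda_{kj}-1}.
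\]
We have $\tau_{10}=\tau_{01}=(a+b)/s=2/(p-2)$, and $\tau_{jk}$ is symmetric and strictly decreasing in each index. Hence, for $j+k\ge2$,
\[
\frac{p-2}{2}\,\tau_{jk}\le\theta:=\frac{\max\{\tau_{20},\tau_{11}\}}{\tau_{10}}<1 .
\]
It follows that
\[
\|1+\psi\|^2-\|1+\psi\|_p^2\ge(1-\theta)\sum x_{jk}-o(\|\psi\|^2)\ge c\|\psi\|^2
\]
far enough along the sequence. This contradicts its choice.
\end{proof}

\subsection{The conclusion on the Heisenberg group}
The group law is $(z,t)(z',t')=(z+z',t+t'+2\operatorname{Im}z\cdot\bar z')$, and the dilations are $\delta_r(z,t)=(rz,r^2t)$. We use Lebesgue measure. Put
\[
\varpi=|z|^2-it,\qquad w=1+\varpi,\qquad V=\int_{\Hn}|w|^{-2d}=\frac{\pi^d}{4^nn!}.
\]
The Cayley transform $\mathcal C=(2z/w,(2-w)/w)$ maps $\Hn$ onto $\Sp$ minus a point. It pulls $\sigma$ back to $V^{-1}|w|^{-2d}d\xi$; see \cite{FL}. Direct substitution gives
\begin{equation}\label{cay}
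1-\mathcal C\xi\cdot\overline{\mathcal C\eta}=\frac{2\,\varpi(\eta^{-1}\xi)}{w(\xi)\overline{w(\eta)}},
\qquad
J_y(\mathcal C\xi)=\frac{e^{i\theta}\,r\,w(\xi)}{w(\delta_r(\xi_0^{-1}\xi))}.
\end{equation}
In the second formula $y=(y',y_d)$, $\xi_0=(z_0,t_0)$, the number $\theta$ is a real constant, and
\[
z_0=\frac{y'}{1+y_d},\qquad r^{-2}+|z_0|^2+it_0=\frac{1-\bar y_d}{1+\bar y_d}.
\]
The map $y\mapsto(\xi_0,r)$ is a bijection from $\mathbb B$ onto $\Hn\times(0,\infty)$. By continuity, \eqref{cay} can be raised to real powers.

\begin{proof}[Proof of Theorem \ref{T3}]
By Proposition \ref{sphere}, the embedding $\iota:\HH\to L^p$ has norm one, and $\iota\iota^*=\gamma^{-1}K$. Hence
\begin{equation}\label{hls}
|(Kg,h)|\le\gamma\,\|\iota^*g\|\,\|\iota^*h\|\le\gamma\|g\|_{p'}\|h\|_{p'} .
\end{equation}
Suppose that equality holds with $g,h\ne0$. Since $K$ is injective, $h$ is a multiple of $g$. Moreover, $f=\iota^*g$ gives equality throughout
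\[
\|f\|^2=(f,g)\le\|f\|_p\|g\|_{p'}\le\|f\|\,\|g\|_{p'}.
\]
So $f\in\mathcal M$, and $g$ is a multiple of $|f|^{p-2}f$, that is, of some $\pi'_y1$. Conversely, such pairs give equality, because $K\pi_y'1=\gamma\pi_y1$.

Now set $F=w^{b-d}\bar w^{a-d}\,g\circ\mathcal C$, and define $G$ from $h$ in the same way. Then $\|F\|_{p'}=V^{1/p'}\|g\|_{p'}$. By \eqref{cay},
\begin{equation}\label{conv}
(Kg)(\mathcal C\xi)=\frac{w^a\bar w^b(\xi)}{2^{a+b}V}\int_{\Hn}k_{a,b}(\eta^{-1}\xi)F(\eta)\,d\eta .
\end{equation}
Thus \eqref{hls} becomes the stated inequality, with constant $(2^dV)^{(a+b)/d}\gamma$. The second formula in \eqref{cay} identifies the extremals.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Take $a=\frac{n+\alpha}2$ and $b=\frac{n-\alpha}2$. Then $s=1$, $p=\frac{2Q}{Q-2}$ and $U_\alpha=w^{-a}\bar w^{-b}$. We have
\[
E_\alpha(u)=\sum_{\nu=1}^n\int_{\Hn}\Big(\frac an|\bar Z_\nu u|^2+\frac bn|Z_\nu u|^2\Big),
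\]
so $E_\alpha^{1/2}$ is an equivalent norm on $\mathscr D^{1,2}(\Hn)$. By \cite{FS} and \cite[Ch.~XIII, \S2]{S}, every $u\in C_c^\infty(\Hn)$ satisfies
\[
u(\xi)=\frac1\kappa\int k_{a,b}(\eta^{-1}\xi)\mathcal L_\alpha u(\eta)\,d\eta,\qquad
\kappa=\frac{2^{2-n}\pi^d}{\Gamma(a)\Gamma(b)} .
\]
Write $u=U_\alpha\,f\circ\mathcal C$ and $\mathcal L_\alpha u=w^{b-d}\bar w^{a-d}\,g\circ\mathcal C$. Then \eqref{conv} gives $Kg=2^{-n}V^{-1}\kappa f$, and $V(g,f)=E_\alpha(u)$. By Lemma \ref{eig}, $\|f\|^2=2^n\gamma\kappa^{-1}E_\alpha(u)$. Since $\gamma=n!/(ab\,\Gamma(a)\Gamma(b))$ and $4ab=n^2-\alpha^2$, we arrive at
\begin{equation}\label{iso}
E_\alpha(u)=(n^2-\alpha^2)V\|f\|^2,\qquad\|u\|_p^p=V\|f\|_p^p .
\end{equation}

By density, $u\mapsto f$ extends to $\mathscr D^{1,2}(\Hn)$, and its image is closed in $\HH$. If $f$ is a polynomial, then $u=O(|w|^{-n})$ and its horizontal gradient is $O(|w|^{-n-1/2})$. A cutoff argument shows that $u\in\mathscr D^{1,2}(\Hn)$. So the map is onto.

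By \eqref{cay}, $f=\pi_y1$ corresponds to $r^nU_\alpha(\delta_r(\xi_0^{-1}\xi))$, up to a factor of modulus one. By \eqref{iso}, the functional of \eqref{eq} is a positive multiple of the one in Proposition \ref{index}. This proves Theorem \ref{T1}. Theorem \ref{T2} follows from Propositions \ref{sphere} and \ref{stab}, since $V^{1-2/p}=V^{1/d}=\pi(4^nn!)^{-1/d}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Write $\omega=\sum\omega_I\,d\bar z^I$. By \cite{FS}, the left side equals $\sum_IE_{n-2q}(\omega_I)$. Apply Theorem \ref{T2} to each coefficient, and use Minkowski's inequality
\[
\Big\|\sum_I|\omega_I|^2\Big\|_{p/2}\le\sum_I\|\omega_I\|_p^2 .
\]
In the case of equality, each $\omega_I$ lies in $\mathcal M_{n-2q}$ and the functions $|\omega_I|$ are proportional. The nonzero $\omega_I$ therefore have the same centre and scale, so they are proportional. The converse is immediate.
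\end{proof}

\subsection{The holomorphic endpoint}\label{hol}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $f=\sum f_j$ be the homogeneous expansion. In this proof $\|\cdot\|$ denotes the norm of $\HH_a$, so
\[
\|f\|^2=\sum_j\frac{(d)_j}{(a)_j}\|f_j\|_2^2 .
\]
By \eqref{mob}, the map $\pi_yf=J_y^a\,f\circ\phi_y$ is unitary on $\HH_a$. Formula \eqref{lq} and Lemma \ref{centre} hold with $b=0$. Take $\Phi=\{\zeta_\nu,i\zeta_\nu\}_{\nu\le d}$. Then $\sum_\Phi M_q(\varphi)=q$ and $\sum_\nu\|\zeta_\nu f\|^2=\sum_j\frac{j+d}{j+a}\|f_j\|^2$. Therefore
\begin{equation}\label{sumh}
\sum_\Phi\big(\|\varphi f\|^2-M_q(\varphi)\|f\|^2\big)=(p-q)\|f\|^2+\frac{2(a-d)}a\sum_j\frac j{j+a}\|f_j\|^2 .
\end{equation}

Suppose $a<d$. The proofs of Lemmas \ref{eig} and \ref{cpt} apply with $b=0$; now $K$ vanishes on $H_{jk}$ for $k\ge1$. The proof of Proposition \ref{sphere} then gives the result, with \eqref{sumh} in place of \eqref{sum}.

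Suppose $a>d$, and let $p<q<2$. In this case $\|f\|^2$ is a constant multiple of $\int_{\mathbb B}|f|^2(1-|\zeta|^2)^{a-d-1}$. The estimate $|f(\zeta)|\le C(1-|\zeta|)^{-d/q}\|f\|_q$ of \cite[7.2.5]{R} gives
\[
\int_\Sp|f(r\zeta)|^2d\sigma\le C(1-r)^{d-2d/q}\|f\|_q^2 .
\]
Since $a>2d/q$, Montel's theorem and dominated convergence show that $\|f\|/\|f\|_q$ has a maximizer $f$ in $H^q$. By \eqref{lq}, it is $q$-centred. By \eqref{exp}, the left side of \eqref{sumh} is now nonpositive. Hence $\|f-f(0)\|^2\le C(q-p)\|f\|^2$, with $C$ independent of $q$, and so
\[
\big(1-C(q-p)\big)\|f\|^2\le|f(0)|^2\le\|f\|_q^2 .
\]
Letting $q\downarrow p$ proves the inequality for polynomials, and by density for all $f\in H^p$.

If $f\ne0$ gives equality, we centre it by Lemma \ref{centre}. Then \eqref{sumh} with $q=p$ shows that it is constant. The functions $\pi_y1$ are the normalized reproducing kernels, and they give equality by invariance.
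\end{proof}

\end{document}
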